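\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\cV{\mathcal{V}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Singular solutions in one dimension]{Singular solutions of parabolic systems with time irregular coefficients in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider divergence type parabolic systems of order $2m$ with $n$ real unknowns and bounded measurable coefficients. In every space dimension, we show that local boundedness of weak solutions holds only when $m=n=1$. In all other cases there are solutions in one space dimension which blow up from smooth data, at rates arbitrarily close to the limit set by the energy inequality. We also obtain one-dimensional blow-up for a smooth autonomous quasilinear system of two equations, and gradient blow-up for a strongly monotone system $u_t=(A(t,u_x))_x$.
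\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the everywhere regularity of solutions to parabolic systems whose coefficients are irregular in time. Our basic object is the system
\begin{equation}\label{sys}
u_t+(-1)^m\sum_{|\alpha|=|\beta|=m}D^\alpha\big(A^{\alpha\beta}(t,x)D^\beta u\big)=0,
\end{equation}
where $x\in\bR^d$, $u$ takes values in $\bR^n$, and the coefficients are bounded, measurable, and strongly elliptic.

A guiding principle of the linear theory is that no regularity in time is needed. For Schauder estimates for second-order equations, see Brandt \cite{Br} and Lieberman \cite{Li}. Dong and Zhang \cite{DZ} proved that if the coefficients of \eqref{sys} are H\"older continuous in $x$ and only measurable in $t$, then $D^mu$ is H\"older continuous, in the interior and up to a smooth Dirichlet boundary. The $L_p$ counterpart is due to Dong and Kim \cite{DK}. When $m=n=1$, the theorem of Nash and Moser \cite{Na,Mos} gives the continuity of $u$ with no regularity of the coefficients in any variable.

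Schauder estimates apply to a nonlinear system only after some continuity of the solution is known. For systems without special structure, this first step is available in low dimensions. If the coefficients of \eqref{sys} are measurable in $x$ and independent of $t$, then solutions are continuous when $d\le 2m$; compare the heat kernel bounds in \cite{Da95,AMT}. For strongly monotone systems $u_t=\operatorname{div}A(Du)$, Ne\v cas and \v Sver\'ak \cite{NS} proved that $Du$ is H\"older continuous when $d\le2$. These arguments rely on differentiating the system in time. The question is whether the low-dimensional theorems, like the Schauder estimates, remain true for time irregular coefficients.

In high dimensions there are stationary counterexamples \cite{DG,Ma,Da97}. For $m=1$ and $d\ge3$, singularities developing from smooth data were constructed in \cite{SJM,SJ,FM}. Mooney \cite{Mo17} settled the case $m=1$, $d=2$, and gave a quasilinear example in the plane with four unknowns. In \cite{Mo21} he found complex-valued solutions, for $m=1$ and $d\geq 2$, that are as singular as the energy estimates permit. These constructions make use of an angular variable. To our knowledge, no discontinuous solution was known for $d=1$, or for $m\ge2$ and $d\le2m$. The one-dimensional examples of Krylov \cite{Kr} and of Dong and Li \cite{DL} concern scalar second-order equations, whose solutions are H\"older continuous.

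We answer the question in the negative, already for $d=1$.
\begin{itemize}
\item For every $(m,n)\ne(1,1)$, solutions of \eqref{sys} can blow up from smooth data. This includes the real scalar equation $u_t+(a(t,x)u_{xx})_{xx}=0$. For typical coefficients with a large ellipticity ratio and a typical smooth right-hand side, the solution is unbounded in every open set.
\item Solutions of $u_t=(a(u)u_x)_x$, with a smooth coefficient and two real unknowns, can become discontinuous or unbounded in finite time. The dimension and the number of unknowns are both the least possible.
\item The gradient can blow up for a strongly monotone system $u_t=(A(t,u_x))_x$ which is uniformly smooth in $u_x$. Thus the theorem of \cite{NS} fails for time irregular coefficients, and the estimate of \cite{DZ} has no nonlinear analogue even when $d=1$ and $x$ does not appear in the system.
\end{itemize}

We now describe the proofs. All three examples are self-similar, but the mechanisms differ. For $m\ge2$ we make the coefficient very large except on $m+1$ thin moving layers, where it is very small. The solution is then close to a spline whose knots move towards one point, and it concentrates while losing little energy. An exact solution is found from a sign change of a matching determinant, which is computed by means of the identity
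\[
-\int_\bR B(yB'+\gamma B)\,dy=\Big(\frac12-\gamma\Big)\int_\bR B^2\,dy
\]
for the B-spline $B$. For $m=1$ and $n=2$, a Riccati substitution turns the problem into a differential inclusion for a plane curve, which we solve with four explicit arcs. For the monotone system we need an inequality between every two points of the profile. Rapidly rotating components allow us to change the relevant two-point kernel by $G_{zz}-G_{yy}$, where $G(y,z)$ is an arbitrary antisymmetric test function. We obtain the inequality by solving a wave equation for $G$.

Several ingredients are borrowed. Choosing the solution first and the coefficients afterwards is the method of \cite{DG,So,SJ}. The spiraling self-similar ansatz is taken from \cite{Mo17,Mo21}, and self-similar coefficients in one dimension appear in \cite{Kr}. Lemma \ref{ext} is a version for monotone maps of the convex extension lemma in \cite{MS}.

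Section 2 contains the notation and the statements, and Section 3 collects three lemmas. The higher-order scalar example is built in Section 4 and the quasilinear one in Section 5. In Section 6 we deduce the two linear theorems. Monotone systems are treated in Section 7.

\section{Main results}
Let $B_r$ be the ball of radius $r$ in $\bR^d$ centered at the origin, and let $Q_r=(-r^{2m},0)\times B_r$. Real $n\times n$ matrix-valued coefficients $A^{\alpha\beta}$ are called \emph{admissible} if they are measurable and, for some $\lambda,K>0$,
\[
|A^{\alpha\beta}|\le K,\qquad \sum_{|\alpha|=|\beta|=m}A^{\alpha\beta}\xi_\beta\cdot\xi_\alpha\ge\lambda\sum_{|\alpha|=m}|\xi_\alpha|^2\quad\text{for all }\xi_\alpha\in\bR^n.
\]
A weak solution in $Q_r$ is a distributional solution with $D^ku\in L_2(Q_r)$ for $0\le k\le m$. When $d=1$ we write $D=\partial_x$ and
\[
Q=(-1,0)\times(-1,1),\qquad Q^*=\overline Q\setminus\{(0,0)\},\qquad \rho=|x|+|t|^{\frac1{2m}}.
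\]
In this case \eqref{sys} reads
\begin{equation}\label{sys1}
u_t+(-1)^mD^m(AD^mu)=0.
\end{equation}
A solution in $C^\infty(Q^*)$ has smooth initial and lateral data.

Our first theorem identifies the triples $(d,m,n)$ for which weak solutions are bounded.

\begin{theorem}\label{linear}
{\rm I.} Let $(m,n)\ne(1,1)$ and $\gamma\in(0,1/2)$. There exist an admissible $A\in C^\infty(Q^*)$ and a weak solution $u\in C^\infty(Q^*)$ of \eqref{sys1} in $Q$ such that $|u|\le C\rho^{-\gamma}$ and
\begin{equation}\label{blow}
\lim_{t\uparrow0}\|u(t,\cdot)\|_{L_p(-r,r)}=\infty\quad\text{for all }r\in(0,1)\text{ and }p>1/\gamma.
\end{equation}

{\rm II.} For any positive integers $d,m,n$, the following are equivalent.
\begin{itemize}
\item[(i)] $m=n=1$.
\item[(ii)] For all admissible coefficients, every weak solution of \eqref{sys} in $Q_1$ is bounded in $Q_{1/2}$.
\item[(iii)] There is $p>2$ such that, for all admissible coefficients, every weak solution of \eqref{sys} in $Q_1$ belongs to $L_\infty((-2^{-2m},0);L_p(B_{1/2}))$.
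\end{itemize}
\end{theorem}

The energy inequality gives the inclusion in (iii) with $p=2$, so Part I is false for $\gamma>1/2$. The ratio $K/\lambda$ in our examples depends on $\gamma$, and we do not try to minimize it.

The next theorem shows that such singularities are not exceptional. Let $\cA(\lambda,K)$ be the set of coefficients on $Q$ which are admissible with constants $\lambda,K$. It is complete in the $L_1(Q)$ metric. For $A\in\cA(\lambda,K)$ and $f$ in the Fr\'echet space $C^\infty(\overline Q)$, let $u_{A,f}\in C([-1,0];L_2(-1,1))$ be the unique weak solution of
\[
\left\{\begin{aligned}
&u_t+(-1)^mD^m(AD^mu)=f\quad\text{in }Q,\\
&u=Du=\dots=D^{m-1}u=0\quad\text{on }\{x=\pm1\},\qquad u=0\quad\text{on }\{t=-1\}.
\end{aligned}\right.
\]

\begin{theorem}\label{generic}
Let $(m,n)\neq(1,1)$ and $p>2$. There exist $\lambda,K>0$ and a dense $G_\delta$ subset of $\cA(\lambda,K)\times C^\infty(\overline Q)$ such that, for every $(A,f)$ in this subset and every open rectangle $I\times I'\subset Q$,
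\[
\sup_{t\in I}\|u_{A,f}(t,\cdot)\|_{L_p(I')}=\infty.
\]
In particular, $u_{A,f}$ is essentially unbounded in every nonempty open subset of $Q$.
\end{theorem}

In the remaining two theorems $m=d=1$. We write a system of two real equations as one complex equation.

\begin{theorem}\label{quasi}
Let $\gamma\in[0,1/2)$. There exist a smooth function $a:\bC\to\bC$, bounded together with all its derivatives and satisfying $\inf\re a>0$, and a weak solution $u\in C^\infty(Q^*;\bC)$ of
\[
u_t=D\big(a(u)Du\big)\quad\text{in }Q
\]
such that
\[
C^{-1}\rho^{-\gamma}\le|u|\le C\rho^{-\gamma},\qquad u(0,x)=c\,|x|^{-\gamma+i\omega}
\]
for some $C,\omega>0$ and $c\ne0$. For $\gamma=0$, the solution is bounded and has no limit at the origin, and $a(u)$ depends only on $|u|$.
\end{theorem}

\begin{theorem}\label{mono}
Let $\gamma\in(0,1/2)$. There exist $n$, $\lambda>0$, and a smooth map $A:[-1,0)\times\bR^n\to\bR^n$ with $A(t,0)=0$,
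\[
D_pA(t,p)\xi\cdot\xi\ge\lambda|\xi|^2,\qquad \sup_{t,p}|D_p^kA(t,p)|<\infty\quad\text{for all }k\ge1,
\]
such that the system
\[
u_t=D\big(A(t,Du)\big)\quad\text{in }Q
\]
has a weak solution $u\in C(\overline Q)\cap C^\infty(Q^*)$ with $|Du(0,x)|=c\,|x|^{-\gamma}$, $c>0$.
\end{theorem}

Such an example is impossible if $A$ is independent of $t$ by \cite{NS}, if $A$ is linear in $p$ by \cite{DZ}, or if $n=1$ by \cite{Na} applied to $Du$. Our proof does not give an explicit $n$, and $A$ is not claimed to be a gradient in $p$.

\section{Technical preparation}
Let $d=1$, $\gamma\in[0,1/2)$, and let $J$ be a real skew-symmetric $n\times n$ matrix. For $t<0$ put
\begin{equation}\label{ss}
R(t)=\exp\Big(-\frac{\log(-t)}{2m}(\gamma I+J)\Big),\qquad y=\frac{x}{(-t)^{1/(2m)}}.
\end{equation}
Thus $R(t)$ is $(-t)^{-\gamma/(2m)}$ times an orthogonal matrix. The function $u=R(t)U(y)$ is called self-similar with profile $U$. It satisfies
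\begin{equation}\label{ut}
u_t=\frac1{2m(-t)}R(t)\big(yU'+\gamma U+JU\big).
\end{equation}
We say that $U$ is \emph{regular} if $u$ extends smoothly to $\{t\le0\}\setminus\{(0,0)\}$.

\begin{lemma}\label{profile}
If $U\not\equiv0$ is regular, then $|D^ku|\le C_k\rho^{-\gamma-k}$ for all $k$, and $D^ku\in L_2(Q)$ for $k\le m$. If $\gamma>0$, then \eqref{blow} holds.
\end{lemma}
\begin{proof}
We have $|D^ku(r^{2m}t,rx)|=r^{-\gamma-k}|D^ku(t,x)|$, and the set $\{\rho=1,\,t\le0\}$ is compact. This gives the pointwise bounds. They imply square integrability because $2\gamma+2m<2m+1$. Finally,
\[
\int_{-r}^r|u(t,x)|^p\,dx=(-t)^{\frac{1-\gamma p}{2m}}\int_{|y|<r(-t)^{-1/(2m)}}|U|^p\,dy,
\]
which tends to infinity when $\gamma p>1$.
\end{proof}

The following solutions will be used for large $|y|$.

\begin{lemma}\label{tails}
Let $\gamma>0$. There are real smooth solutions $\Phi_0,\dots,\Phi_{m-1}$ of
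\[
(-1)^m\Phi^{(2m)}+\frac1{2m}(y\Phi'+\gamma\Phi)=0\quad\text{in }\bR
\]
such that $\Phi_l^{(m+k)}(0)=\delta_{kl}$ for $0\le k,l\le m-1$, and $(-t)^{-\gamma/(2m)}\Phi_l(y)$ extends smoothly to $\{t\le0,\ x>0\}$.
\end{lemma}
\begin{proof}
The roots of $z^{2m}=(-1)^{m+1}$ come in pairs $\pm z$, and none is purely imaginary. Let $z_1,\dots,z_m$ be those with positive real part, and set
\begin{equation}\label{laplace}
v_j(t,x)=\int_0^\infty e^{r^{2m}t-z_jrx}\,r^{\gamma-1}\,dr.
\end{equation}
This function is smooth in $\{t<0\}\cup\{t\le0,\,x>0\}$ and solves $v_t+(-1)^mD^{2m}v=0$. A change of variables gives $v_j(t,x)=(-t)^{-\gamma/(2m)}v_j(-1,y)$. Moreover,
\[
D^{m+k}v_j(-1,0)=(-z_j)^{m+k}\int_0^\infty e^{-r^{2m}}r^{m+k+\gamma-1}\,dr.
\]
Up to nonzero factors in the rows and columns, this is a Vandermonde matrix. We may therefore take for $\Phi_l$ the real part of a suitable linear combination of the $v_j(-1,\cdot)$.
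\end{proof}

The last lemma is needed only in Section 7. Its proof uses Kirszbraun's theorem \cite{Ki}: a Lipschitz map from a subset of $\bR^n$ to $\bR^n$ extends to $\bR^n$ with the same Lipschitz constant. The use of this theorem for monotone maps goes back to Minty \cite{Mi}.

\begin{lemma}\label{ext}
Let $\cC\subset\bR^n$ be a compact set containing $0$ such that $\cC\setminus\{0\}$ is a smooth embedded curve without boundary. Let $F:\cC\to\bR^n$ be smooth on $\cC\setminus\{0\}$, with $F(p)=p$ near $0$. Assume that
\[
(F(p)-F(q))\cdot(p-q)>0\quad\text{for distinct }p,q\in\cC,
\]
and that $\partial_\tau F\cdot\tau>0$ for every unit tangent vector $\tau$. Then $F$ has a smooth extension $A_0:\bR^n\to\bR^n$ whose derivatives of positive order are bounded, and such that $DA_0\,\xi\cdot\xi\ge\lambda|\xi|^2$ for some $\lambda>0$.
\end{lemma}
\begin{proof}
Extend $F(p)-p$ to a map $G\in C_0^\infty(\bR^n\setminus\{0\})$. Take a nonnegative $\chi\in C_0^\infty(\bR^n\setminus\{0\})$ equal to $1$ on $\supp G$. The nearest point projection $\pi$ onto $\cC$ is smooth near $\cC\cap\supp\chi$. Hence
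\[
A_1(p)=p+G(p)+\Lambda\chi(p)(p-\pi(p))
\]
is a smooth extension of $F$ to a neighborhood of $\cC$. On $\cC$ we have $DA_1=I+DG+\Lambda\chi P^\perp$, where $P^\perp$ is the projection onto the normal space. Outside $\supp G$ this matrix is at least $I$. On the compact set $\cC\cap\supp G$, the quadratic form of $I+DG$ is positive on the tangent line. Thus for large $\Lambda$ the quadratic form of $DA_1$ is positive definite on all of $\cC$.

It follows that, for some $\lambda_1>0$,
\[
(A_1(p)-A_1(q))\cdot(p-q)\ge\lambda_1|p-q|^2
\]
for all $p,q$ in a compact neighborhood $\mathcal N$ of $\cC$. Indeed, otherwise we find pairs violating the inequality with $\lambda_1\to0$ and converging to points $p,q\in\cC$. If $p\ne q$, this contradicts the hypothesis, and if $p=q$, it contradicts the positivity of $DA_1(p)$.

Since $A_1$ is Lipschitz on $\mathcal N$, the map $p-\theta A_1(p)$ has Lipschitz constant less than $1$ there for small $\theta>0$. Let $T$ be its Kirszbraun extension. Then $A_2(p)=(p-T(p))/\theta$ is a Lipschitz, strongly monotone extension of $A_1|_{\mathcal N}$. Its mollifications $A_2^\delta$ have the same constants, and converge to $A_1$ in $C^1_{\rm loc}$ in the interior of $\mathcal N$. Take a cutoff function $\zeta$ supported in this interior and equal to $1$ near $\cC$. For small $\delta$, the map $A_0=A_2^\delta+\zeta(A_1-A_2^\delta)$ has the required properties.
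\end{proof}

\section{Examples for higher-order scalar equations}
Here $n=1$ and $J=0$. Our goal is the following proposition.

\begin{proposition}\label{scalar}
Let $m\ge2$ and $\gamma\in(0,1/2)$. There exist a smooth positive function $a$ on $\bR$, constant outside a bounded interval, and a real regular profile $U\not\equiv0$ such that
\begin{equation}\label{ode}
(-1)^m(aU^{(m)})^{(m)}+\frac1{2m}(yU'+\gamma U)=0\quad\text{in }\bR.
\end{equation}
\end{proposition}

\subsection{The matching determinant}
With $b=1/a$ and $\sigma=aU^{(m)}$, equation \eqref{ode} becomes
\begin{equation}\label{pair}
U^{(m)}=b\sigma,\qquad \sigma^{(m)}=\frac{(-1)^{m+1}}{2m}(yU'+\gamma U).
\end{equation}
Let $Y=(U,\dots,U^{(m-1)},\sigma,\dots,\sigma^{(m-1)})$. Because $m\ge2$, the derivative $U'$ is one of the entries of $Y$. Therefore \eqref{pair} has the form
\begin{equation}\label{first}
Y'=(M(y)+b(y)N)Y,
\end{equation}
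where $M$ is smooth and independent of $b$. The constant matrix $N$ puts the entry $\sigma$ in the position of $U^{(m-1)}$ and zeros elsewhere, so $N^2=0$.

Take a nonnegative $\phi\in C_0^\infty(-1,1)$ with unit integral. For $\varepsilon\in(0,1/2)$ and $\theta>0$, set
\[
b(y)=\varepsilon^{2m}+\theta\sum_{j=0}^m\frac{w_j}\varepsilon\,\phi\Big(\frac{y-j}\varepsilon\Big),\qquad w_j=\binom mj.
\]
Outside $(-1,m+1)$ we have $b=\varepsilon^{2m}$. By Lemma \ref{tails}, the functions
\[
U_l^+(y)=\varepsilon^{m-l}\Phi_l(\varepsilon y),\qquad U_l^-(y)=(-1)^{m+l}\varepsilon^{m-l}\Phi_l(-\varepsilon y),
\]
$0\le l\le m-1$, solve \eqref{ode} for $y\ge m+1$ and for $y\le-1$, respectively. Each of the two families is linearly independent. Let $Y_l^+$ and $Y_l^-$ be the corresponding vectors at $y=m+1$ and at $y=-1$. Let $T$ be the transfer matrix of \eqref{first} from $-1$ to $m+1$, and define
\[
\Delta(\varepsilon,\theta)=\det\big(TY_0^-,\dots,TY_{m-1}^-,Y_0^+,\dots,Y_{m-1}^+\big).
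\]
This is a real continuous function of $\theta$.

If $\Delta(\varepsilon,\theta)=0$, then \eqref{ode} has a nonzero solution which is a combination of the $U_l^-$ for $y\le-1$ and of the $U_l^+$ for $y\ge m+1$. By Lemma \ref{tails} it is a regular profile. It therefore suffices to find a zero of $\Delta$.

\subsection{The limit $\varepsilon\to0$}
Let $e\in\bR^{m+1}$ be the vector with entries $e_j=(-1)^jw_j$. For $c=(c_0,\dots,c_m)$, put
\[
U_c(y)=\sum_{j=0}^mc_j\frac{(y-j)_+^{m-1}}{(m-1)!}.
\]
Since $m$th differences annihilate polynomials of degree less than $m$, the B-spline $B=U_e$ is supported in $[0,m]$. It is Lipschitz continuous because $m\ge2$.

\begin{lemma}\label{det}
There is a constant $c_*\ne0$, independent of $\theta$, such that
\[
\lim_{\varepsilon\to0}\Delta(\varepsilon,\theta)=c_*\theta^{m+1}\Big(\frac{2^m}\theta-\frac{1-2\gamma}{4m}\int_\bR B^2\,dy\Big).
\]
\end{lemma}
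\begin{proof}
We have $\Phi_l^{(m)}(z)=z^l/l!+O(z^m)$. Hence, locally uniformly with all derivatives,
\[
U_l^\pm\to0,\qquad \varepsilon^{-2m}(U_l^\pm)^{(m)}\to y^l/l!.
\]
On $[j-\varepsilon,j+\varepsilon]$ the matrix $M+\varepsilon^{2m}N$ has $L_1$ norm $O(\varepsilon)$. By Gronwall's inequality, the transfer matrix across this interval tends to $\exp(\theta w_jN)=I+\theta w_jN$. Between these intervals, $b\to0$. Thus $T$ converges to the transfer matrix of the problem in which the first equation of \eqref{pair} is replaced by
\begin{equation}\label{limit}
U^{(m)}=\theta\sum_{j=0}^mw_j\sigma(j)\delta_j.
\end{equation}

We solve the limit problem starting from $U=0$ and $\sigma=\sum_{l<m}p_ly^l/l!$ for $y<0$. The solution has the form
\[
U=U_c,\qquad\sigma=\sum_{l<m}p_l\frac{y^l}{l!}+\sigma_c,
\]
where $\sigma_c\in W^m_{\infty,\rm loc}$ vanishes for $y<0$ and solves the second equation of \eqref{pair} with $U=U_c$. The number $\sigma_c(j)$ depends only on $c_0,\dots,c_{j-1}$. Hence $\sigma_c(j)=(Lc)_j$ for a strictly lower triangular matrix $L$ independent of $\theta$. Introduce
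\[
E=\big(j^l/l!\big)_{0\le j\le m,\ 0\le l\le m-1},\qquad X=\theta^{-1}\operatorname{diag}(w_0^{-1},\dots,w_m^{-1})-L.
\]
Then \eqref{limit} says that $Xc=Ep$. Also, $\det X=\theta^{-m-1}\prod_j w_j^{-1}$.

For $y>m$, the function $U_c$ is a polynomial whose coefficients are fixed nonzero multiples of the entries of $E^Tc$. So the first $m$ entries of $Y(m+1)$ are obtained from $E^TX^{-1}Ep$ by an invertible matrix independent of $\theta$. The limits of the $Y_l^+$ form a basis of the subspace on which these $m$ entries vanish. Consequently, $\lim\Delta$ is a fixed nonzero multiple of $\det(E^TX^{-1}E)$.

The range of $E$ is $e^\perp$. We apply Cramer's rule to $X^{-1}$ in an orthonormal basis whose last vector is $e/|e|$, and obtain
\[
\det(E^TX^{-1}E)=\det(E^TE)\,\frac{e\cdot Xe}{|e|^2\det X}.
\]
Here $e\cdot Xe=2^m/\theta-e\cdot Le$. Since $B^{(m)}=\sum_je_j\delta_j$, integration by parts gives
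\begin{align*}
e\cdot Le&=\sum_{j=0}^me_j\sigma_e(j)=(-1)^m\int_\bR B\sigma_e^{(m)}\,dy\\
&=-\frac1{2m}\int_\bR B(yB'+\gamma B)\,dy=\frac{1-2\gamma}{4m}\int_\bR B^2\,dy.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{scalar}]
Since $\gamma<1/2$, the limit in Lemma \ref{det} takes opposite signs at two positive values $\theta_1,\theta_2$. The same is true of $\Delta(\varepsilon,\cdot)$ for some small $\varepsilon>0$. Hence $\Delta(\varepsilon,\cdot)$ vanishes between $\theta_1$ and $\theta_2$.
\end{proof}

\section{Examples for quasilinear systems}
In this section $m=1$, $\bR^2$ is identified with $\bC$, and $\gamma\in[0,1/2)$. For $\omega\in(0,1)$ we put
\[
\kappa=\gamma-i\omega,\qquad \nu=1-\kappa=1-\gamma+i\omega.
\]
We look for $u=(-t)^{-\kappa/2}U(y)$, which corresponds to $J=-i\omega$ in \eqref{ss}.

\subsection{A differential inclusion}
For $\xi\in\bC\setminus\{0,1\}$, define the open convex cone
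\[
\cK(\xi)=\Big\{v\in\bC:\ \re\frac v{\xi(\xi-1)}>0,\quad\im\frac{\bar\kappa v}\xi>0\Big\}.
\]
The first inequality will give ellipticity. The second will allow us to write the coefficient as a function of $u$.

\begin{lemma}\label{curve}
There exist $\omega\in(0,1)$ and a smooth curve $\xi:\bR\to\bC\setminus\{0,1\}$ with the following properties.
\begin{itemize}
\item[(a)] $\dot\xi+\xi-\nu\in\cK(\xi)$ for all $s\in\bR$.
\item[(b)] $\xi=\nu+ie^{2s}$ near $s=-\infty$, and $\xi=1+c_0\kappa e^{-2s}$ near $s=+\infty$, where $c_0>0$.
\item[(c)] If $\gamma>0$, then
\[
\ell:=\int_\bR\im\frac{\bar\kappa(\dot\xi+\xi-\nu)}\xi\,ds<2\pi\gamma.
\]
\end{itemize}
\end{lemma}
\begin{proof}
We join four arcs, with $\omega\in(0,1)$ arbitrary for the moment. Note that $0<\arg\bar\kappa\le\pi/2$, and that $\re(v/z)$ has the sign of $\re(\bar vz)$.

\emph{Arc 1.} Let $\xi=\nu+ie^{2s}$ until the curve reaches $\xi_1=1-\gamma+i$. Then $\dot\xi+\xi-\nu=3ie^{2s}$. We have
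\[
\re\big(-i\xi(\xi-1)\big)=(1-2\gamma)\im\xi>0.
\]
Since $0<\arg\xi<\pi/2$, we also have $\arg(\bar\kappa i/\xi)\in(0,\pi)$. Thus (a) holds on this arc.

\emph{Arc 2.} Put $\eta=\xi_1-1/2$. Follow the segment $\xi=1/2+r\eta$, $r\ge1$, up to the point $\xi_2$ with $\re\xi_2=2$. This point does not depend on $\omega$. Since $|\eta|\geq1$ and $\re\eta=1/2-\gamma>0$,
\[
\re\big(\bar\eta\,\xi(\xi-1)\big)=(r^2|\eta|^2-1/4)\re\eta>0.
\]
Also $0<\arg\xi<\arg\eta<\pi/2$, so $\arg(\bar\kappa\eta/\xi)\in(0,\pi)$. Hence the tangent vector $\eta$ belongs to $\cK(\xi)$.

\emph{Arc 3.} Let $\varphi=\arg\xi_2\in(0,\pi/2)$, $L_0=1+2\tan\varphi$, and $L=L_0+\gamma/\omega$. Follow the spiral $\xi=\xi_2e^{(L-i)r}$, $r\ge0$. The quantity $\omega(\re\xi-1)+\gamma\im\xi$ is positive at $r=\varphi$ and negative at $r=\varphi+\pi/2$. We stop at its first zero $r_3>\varphi$. There $\im\xi<0$, so the endpoint is $1+\kappa\tau_3$ for some $\tau_3>0$.

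The tangent vector $v=(L-i)\xi$ satisfies $\im(\bar\kappa v/\xi)=\omega L_0>0$. The other inequality defining $\cK(\xi)$ reads
\[
L(\re\xi-1)-\im\xi>0.
\]
For $r\le\varphi$ it holds because $\re\xi\ge2$ and $\im\xi\le\tan\varphi\,\re\xi$. For $\varphi<r\le r_3$ it holds because $\im\xi<0$ and $\re\xi\ge1$. Hence $v\in\cK(\xi)$.

We traverse Arcs 2 and 3 with $dr/ds=\Lambda$. Then $\dot\xi+\xi-\nu=\Lambda(d\xi/dr+O(1/\Lambda))$. By compactness, (a) holds on both arcs if $\Lambda$ is large.

\emph{Arc 4.} Choose a smooth function $q$ on $[0,\infty)$ with $\tau\le q(\tau)<1+\tau$ and $q(\tau)=2\tau$ near $0$. Let $\xi=1+\kappa\tau(s)$, where $\dot\tau=-q(\tau)$ and $\tau$ starts from $\tau_3$. Then $\tau=c_0e^{-2s}$ for large $s$, and
\[
\dot\xi+\xi-\nu=\kappa\big(1+\tau-q(\tau)\big),\qquad 0<1+\tau-q(\tau)\le1.
\]
We have $\kappa/(\xi(\xi-1))=1/(\tau\xi)$, while $\re\xi>0$ and $\im\xi<0$. Thus $\kappa\in\cK(\xi)$, and (a) holds.

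If $\gamma=0$, we take $\omega=1/2$. If $\gamma>0$, we choose $\omega$ by estimating $\ell$. Arc 1 contributes $\frac32\im(\bar\kappa\log(\xi_1/\nu))$. Arc 2 contributes the positive number $\im(\bar\kappa\log(\xi_2/\xi_1))$, up to $O(1/\Lambda)$. Apart from this error, their sum is at most
\[
\frac32\im\Big(\bar\kappa\log\frac{\xi_2}\nu\Big)\le\frac{3\pi}4\gamma+\frac32\omega\log(2|\xi_2|).
\]
Arc 3 contributes at most $\pi\omega L_0+O(1/\Lambda)$. Arc 4 contributes at most
\[
\int_0^{\tau_3}\frac{|\kappa|^2\omega\tau}{|1+\kappa\tau|^2}\,\frac{d\tau}{q(\tau)}\le2\omega\int_0^\infty\frac{d\tau}{(1+\gamma\tau)^2}=\frac{2\omega}\gamma.
\]
Hence $\ell\le3\pi\gamma/4+C(\gamma)\omega+C(\gamma,\omega)/\Lambda$. Choosing first $\omega$ small and then $\Lambda$ large gives (c).

It remains to round the three corners. Condition (a) is open in $(\xi,\dot\xi)$ and convex in $\dot\xi$. So at a corner it holds in a neighborhood of the corner point, for all velocities near the segment joining the two one-sided velocities. Replace $\xi$ by $\xi+\zeta(\xi^\delta-\xi)$, where $\xi^\delta$ is a mollification, and $0\le\zeta\le1$ is a cutoff function with small support which equals $1$ near the corner. For small $\delta$ the new velocity is close to that segment, and (a) holds. As $\delta\to0$, the modification tends to zero uniformly and in $W_1^1$, so (c) is preserved as well.
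\end{proof}

\subsection{Proof of Theorem \ref{quasi}}
For $y>0$, evaluate the curve of Lemma \ref{curve} at $s=\log y$ and define
\[
g=-\frac{\dot\xi+\xi-\nu}\xi,\qquad\log U(y)=\int_0^yg\,\frac{dy}y,\qquad b(y)=\frac{y^2(1-\xi)}{2g}.
\]
By (a), $g\ne0$ and $\re b>0$. Since $yU'=gU$, we have $2bU'=yU(1-\xi)$. Differentiating, we get
\begin{equation}\label{qode}
2(bU')'=U\big((1+g)(1-\xi)-\dot\xi\big)=U(1+g-\nu)=yU'+\kappa U.
\end{equation}

By (b), the functions are explicit at both ends. For small $y$,
\begin{equation}\label{near0}
\xi=\nu+iy^2,\qquad U=\Big(1+\frac{iy^2}\nu\Big)^{-3/2},\qquad b=\frac{\xi(\xi-1)}{6i}.
\end{equation}
In particular, $\re b(0)=(1-2\gamma)\omega/6>0$. For large $y$, with $\tau=c_0y^{-2}$, we have $g=-\kappa(1-\tau)/(1+\kappa\tau)$, and therefore
\begin{equation}\label{nearinf}
U=c\,y^{-\kappa}(1+\kappa\tau)^{-\frac{1+\kappa}2},\qquad b=\frac{c_0(1+\kappa\tau)}{2(1-\tau)},
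\end{equation}
where $c\ne0$. Thus the even extensions of $U$ and $b$ are smooth on $\bR$ and satisfy \eqref{qode}, $b$ is bounded, and $\inf\re b>0$.

By \eqref{ut}, the function $u=(-t)^{-\kappa/2}U(y)$ solves $u_t=D(b(y)Du)$ for $t<0$. For large $|y|$,
\[
u=c\,|x|^{-\kappa}\big(1-c_0\kappa t/x^2\big)^{-\frac{1+\kappa}2}.
\]
Hence $U$ is regular and $u(0,x)=c|x|^{-\gamma+i\omega}$. Since $u$ does not vanish on $\{\rho=1,\,t\le0\}$, its modulus is comparable to $\rho^{-\gamma}$. By Lemma \ref{profile}, $u$ is a weak solution in $Q$.

We now express $b(y)$ through $u$. Let $\vartheta(y)=\im(\bar\kappa\log U(y))$. By (a), $\vartheta'<0$ on $(0,\infty)$, so $\vartheta$ decreases from $0$ to $-\ell$. By \eqref{near0}, near $y=0$ both $b$ and $\vartheta$ are smooth functions of $y^2$. By \eqref{nearinf} and $\im(\bar\kappa\kappa)=0$, near $y=\infty$ both are smooth functions of $\tau$; in particular, $\ell<\infty$. Moreover,
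\[
\frac{d\vartheta}{d(y^2)}\Big|_{y=0}=-\frac{3\big(\gamma(1-\gamma)+\omega^2\big)}{2|\nu|^2}\neq0,\qquad\frac{d\vartheta}{d\tau}\Big|_{\tau=0}=\frac{|\kappa|^2\omega}2\ne0.
\]
It follows that $b=\tilde b(\vartheta)$, where $\tilde b$ is smooth on the closed interval $[-\ell,0]$ and has positive real part. Extend $\tilde b$ smoothly to $\bR$, keeping the real part positive. If $\gamma=0$, we make it constant outside a bounded set. If $\gamma>0$, we make it $2\pi\gamma$-periodic, which is possible by (c). In both cases
\[
a_0(z)=\tilde b\big(\im(\bar\kappa\log z)\big)=\tilde b\big(\omega\log|z|+\gamma\arg z\big)
\]
is a single-valued smooth function on $\bC\setminus\{0\}$. Since $-\frac\kappa2\log(-t)+\log U$ is a logarithm of $u$, we have $a_0(u)=b(y)$.

Finally, take a smooth radial function $0\le\chi\le1$ which vanishes near $0$ and equals $1$ for $|z|\ge\inf_Q|u|>0$. Then $a=\chi a_0+1-\chi$ has all the stated properties. \qed

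\section{Proofs of Theorems \ref{linear} and \ref{generic}}
\begin{proof}[Proof of Theorem \ref{linear}]
If $m\ge2$ and $n=1$, take $A=a(y)$ and $u=(-t)^{-\gamma/(2m)}U(y)$ from Proposition \ref{scalar}. The coefficient is smooth in $Q^*$ because $a$ is constant for large $|y|$. If $m=1$ and $n=2$, take $u$ from Theorem \ref{quasi}, and let $A$ be the matrix of multiplication by $a(u(t,x))$. In both cases Part I follows from \eqref{ut} and Lemma \ref{profile}. For larger $n$, we append zero components to $u$ and an identity block to $A$.

In Part II, (i) implies (ii) by \cite{Na,Mos}, and (ii) obviously implies (iii). Suppose that $(m,n)\ne(1,1)$ and $p>2$. Choose $\gamma\in(1/p,1/2)$ and regard the solution from Part I as a function of $(t,x_1)$. It solves \eqref{sys} with $A^{\alpha\alpha}=A(t,x_1)$ for $\alpha=(m,0,\dots,0)$, $A^{\alpha\alpha}=I$ for the other $\alpha$, and $A^{\alpha\beta}=0$ for $\alpha\ne\beta$. By \eqref{blow}, (iii) fails.
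\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Fix $\gamma\in(1/p,1/2)$. Let $A_*,u_*$ be given by Part I of Theorem \ref{linear}, and let $\lambda,K$ be the constants of $A_*$. By the energy inequality,
\[
\sup_t\|(u_{\tilde A,\tilde f}-u_{A,f})(t,\cdot)\|_{L_2}\le C\|(\tilde A-A)D^mu_{A,f}\|_{L_2(Q)}+C\|\tilde f-f\|_{L_2(Q)}.
\]
By dominated convergence, the right-hand side tends to zero as $(\tilde A,\tilde f)\to(A,f)$. Fatou's lemma then shows that the set
\[
\mathcal F=\Big\{(A,f):\ \sup_{t\in I}\|u_{A,f}(t,\cdot)\|_{L_p(I')}\le k\Big\}
\]
is closed for each rectangle $I\times I'$ and each integer $k$. It suffices to consider rectangles with rational vertices. By Baire's theorem, we need only show that $\mathcal F$ has empty interior.

Given $(A,f)$, fix $X_0=(t_0,x_0)\in I\times I'$ and a small $r>0$. Let $\tilde A=A_*(\cdot-X_0)$ in $X_0+Q_r$ and $\tilde A=A$ elsewhere. Then $\tilde A\to A$ in $L_1$ as $r\to0$. Take a smooth function $\zeta$ which equals $1$ near $X_0$ and has compact support in $\{|t-t_0|<r^{2m},\,|x-x_0|<r\}$. For $t<t_0$, set
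\[
v=\zeta u_*(\cdot-X_0),\qquad f_0=v_t+(-1)^mD^m(\tilde AD^mv).
\]
The function $f_0$ vanishes near $X_0$ and is smooth in $\overline Q\cap\{t\le t_0\}$. Extend it to an element of $C^\infty(\overline Q)$. By uniqueness, $u_{\tilde A,f_0}=v$ for $t<t_0$. By \eqref{blow} and linearity, for $\varepsilon\neq0$ the pairs $(\tilde A,f)$ and $(\tilde A,f+\varepsilon f_0)$ cannot both belong to $\mathcal F$. Taking $r$ and then $\varepsilon$ small, we see that $(A,f)$ is not an interior point of $\mathcal F$.
\end{proof}

\begin{remark}
Suppose that $P\ne0$, $S\cdot P\ge c|P|^2$, and $|S|\le C|P|$. As in \cite{So,JMS}, we can write $S=\hat AP$ with the symmetric, bounded, uniformly positive matrix
\[
\hat A=\frac{S\otimes S}{S\cdot P}+I-\frac{P\otimes P}{|P|^2}.
\]
Taking $P=D^mu$ and $S=AD^mu$, with $\hat A=I$ where $P=0$, shows that Part II of Theorem \ref{linear} also holds within the class of symmetric coefficients.

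The same formula removes $f$ from Theorem \ref{generic} at the cost of one more unknown. Write $f=(-1)^{m+1}D^mF$ with $F$ bounded, and take $P=(D^mu,\Lambda)$ and $S=(AD^mu+F,\Lambda)$ with $\Lambda$ large. Then $(u,\Lambda x^m/m!)$ is a nowhere locally bounded solution of a homogeneous system \eqref{sys1}. Nowhere continuous solutions of elliptic systems with $d\ge3$ were constructed in \cite{JMS}.
\end{remark}

\section{Examples for monotone systems}
In this section $m=1$ and $\gamma\in(0,1/2)$. To a smooth map $\Psi:\bR\to\bR^n$ and a skew-symmetric matrix $J$ we associate
\[
U=\Psi'',\qquad S=\tfrac12\big(y\Psi'+(\gamma-2)\Psi+J\Psi\big).
\]
The function $\psi=(-t)R(t)\Psi(y)$ then satisfies
\begin{equation}\label{psi}
D^2\psi=R(t)U(y),\qquad\psi_t=R(t)S(y).
\end{equation}
We want $S$ to be a monotone function of $U$. Define the symmetric kernel
\[
H_\Psi(y,z)=S(y)\cdot U(z)+U(y)\cdot S(z).
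\]
It is additive under direct sums of pairs $(\Psi,J)$. For a symmetric kernel $H$, put
\[
\cV H(y,z)=\tfrac12H(y,y)+\tfrac12H(z,z)-H(y,z),
\]
so that $\cV H_\Psi=(S(y)-S(z))\cdot(U(y)-U(z))$. We use the notation
\[
s=\frac{y+z}2,\qquad h=y-z,\qquad\mu=\min\{1,h^2\}.
\]
Since $\cV H$ is even in $h$ and vanishes at $h=0$,
\begin{equation}\label{VC2}
|\cV H|\le C\|H\|_{C^2(\bR^2)}\,\mu.
\end{equation}

\subsection{Two building blocks}
In both blocks $J=0$. The first one carries the singularity. Let
\[
\Phi(y)=\int_0^\infty e^{-r^2-ry}r^{\gamma-1}\,dr
\]
be the profile of \eqref{laplace} for $m=1$. It solves $2\Phi''=y\Phi'+\gamma\Phi$ and decreases to $0$ as $y\to\infty$. Restricting the integral to $r<1/y$, we find
\begin{equation}\label{Phi}
\Phi(y)\ge cy^{-\gamma},\qquad-\Phi'(y)\ge cy^{-\gamma-1}\quad\text{for }y\ge1.
\end{equation}
If $\Psi_+''=\Phi$, the associated $S$ satisfies $S''=\Phi''$. Adding $p_0+p_1y$ to $\Psi_+$ changes $2S$ by $(\gamma-2)p_0+(\gamma-1)p_1y$, so we can arrange that $S=\Phi$.

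Take a smooth $\zeta$ with $\zeta=0$ for $y\le0$ and $\zeta=1$ for $y\ge1/2$, and set
\[
\Psi_0(y)=\big((\zeta\Psi_+)(y),\,(\zeta\Psi_+)(-y)\big)\in\bR^2,\qquad\Gamma_0=\cV H_{\Psi_0}.
\]
The associated functions $U_0,S_0$ are bounded and Lipschitz, and
\begin{equation}\label{U0}
U_0=S_0=(\Phi(y),0)\ \text{ for }y\ge1,\qquad U_0=S_0=(0,\Phi(-y))\ \text{ for }y\le-1.
\end{equation}
Therefore $|\Gamma_0|\le C_0\mu$ everywhere. For $|y|,|z|\ge1$ we have
\begin{equation}\label{G0}
\Gamma_0=\begin{cases}(\Phi(|y|)-\Phi(|z|))^2&\text{if }yz>0,\\ \Phi(|y|)^2+\Phi(|z|)^2&\text{if }yz<0.\end{cases}
\end{equation}
Thus $\Gamma_0$ can be negative only where $\min\{|y|,|z|\}<1$.

The second block is monotone on average along each line $h=\text{const}$.

\begin{lemma}\label{good}
There is a real function $\Psi_1\in C_0^\infty(\bR)$ such that the even function $f(h)=\int_\bR H_{\Psi_1}\,ds$ satisfies $f(0)-f(h)\ge c\mu$ for some $c>0$.
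\end{lemma}
\begin{proof}
For a real Schwartz function $\Psi$, put $W=\Psi'$ and $P(h)=\int W(z+h)W(z)\,dz$. Since $2S'=yW'+(\gamma-1)W$, integration by parts gives
\[
f(h)=-\int_\bR\big(S'(z+h)W(z)+W(z+h)S'(z)\big)\,dz=\tfrac12\big((3-2\gamma)P-hP'\big).
\]
With $q(h)=(P(0)-P(h))/h^2$, this becomes
\[
f(0)-f(h)=\tfrac12h^2\big((1-2\gamma)q-hq'\big).
\]
For $\Psi=e^{-2y^2}$, the function $P$ is a positive multiple of $(1-2h^2)e^{-h^2}$. So $q$ is the same multiple of
\[
\frac{1-e^{-h^2}}{h^2}+2e^{-h^2},
\]
which decreases in $|h|$. Hence $f(0)-f(h)\ge c\mu$ for the Gaussian. The even function $f\in C^2(\bR)$ depends continuously on $\Psi$ in the Schwartz topology. The inequality therefore persists, with a smaller $c$, for a sufficiently close compactly supported approximation $\Psi_1$.
\end{proof}

\subsection{Redistribution by the wave operator}
We next pass from positivity on average to pointwise positivity.

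\begin{lemma}\label{wave}
There exist $b>0$ and an antisymmetric $G\in C_0^\infty(\bR^2)$ such that
\[
\Gamma_*=\Gamma_0+\cV\big(bH_{\Psi_1}+G_{zz}-G_{yy}\big)
\]
has the following property. For every $L\geq1$ there is $c_L>0$ with $\Gamma_*\ge c_L\mu$ whenever $\min\{|y|,|z|\}\le L$.
\end{lemma}
\begin{proof}
\emph{Step 1.} Let $f$ be as in Lemma \ref{good}, with support in $[-h_0,h_0]$. Then $f(0)>0$. Put $g(s)=\int H_{\Psi_1}\,dh$. Since $\int\Psi_1''=0$, both $f$ and $g$ have integral zero.

Let $\alpha,\beta\in C_0^\infty(\bR)$, with $\beta$ even, $\int\beta=1$, and $b:=\int\alpha>0$. The kernel
\begin{equation}\label{H}
H=f(h)\alpha(s)+b\,\beta(h)g(s)
\end{equation}
has the same integrals as $bH_{\Psi_1}$ along all lines $s=\text{const}$ and $h=\text{const}$. Therefore
\[
G=-\frac12\int_{-\infty}^s\int_{-\infty}^h(H-bH_{\Psi_1})\,dh'\,ds'
\]
is smooth, compactly supported, and odd in $h$. Since $\partial_z^2-\partial_y^2=-2\partial_s\partial_h$, we get $H=bH_{\Psi_1}+G_{zz}-G_{yy}$. It remains to choose $\alpha$ and $\beta$.

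\emph{Step 2.} For any smooth $\alpha\ge0$,
\[
\cV(f\alpha)=(f(0)-f(h))\alpha(s)+f(0)\Big(\frac{\alpha(y)+\alpha(z)}2-\alpha(s)\Big).
\]
Consequently,
\begin{equation}\label{Vfa}
\begin{aligned}
\cV(f\alpha)&=\tfrac12f(0)(\alpha(y)+\alpha(z))&&\text{if }|h|>h_0,\\
\cV(f\alpha)&\ge\mu\Big(c\,\alpha(s)-C\max_{|s'-s|\le h_0}|\alpha''(s')|\Big)&&\text{if }|h|\le h_0.
\end{aligned}
\end{equation}
The function $\alpha_\infty(s)=1/\cosh(\varepsilon s)$ satisfies $|\alpha_\infty'|\le\varepsilon\alpha_\infty$ and $|\alpha_\infty''|\le\varepsilon^2\alpha_\infty$. Fix $\varepsilon$ so small that, for $\alpha=\alpha_\infty$, the last bracket is at least $c\alpha_\infty(s)/2$.

Let $\alpha_r(s)=\alpha_\infty(s)\eta(s/r)$, where $\eta\in C_0^\infty(-2,2)$, $0\le\eta\le1$, and $\eta=1$ on $[-1,1]$. For large $r$, \eqref{Vfa} yields the following, with constants independent of $r$:
\begin{itemize}
\item $\cV(f\alpha_r)\ge c_1\mu$ if $\min\{|y|,|z|\}\le1$;
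\item $\cV(f\alpha_r)\ge0$ outside $Z_1=\{|h|\le h_0,\ r/2\le|s|\le3r\}$;
\item $\cV(f\alpha_r)\ge-Ce^{-\varepsilon r/2}h^2$ in $Z_1$.
\end{itemize}

\emph{Step 3.} In \eqref{H} take $\alpha=c_1^{-1}(C_0+1)\alpha_r$. Then $b$ is bounded independently of $r$. Take $\beta$ supported in $\{r\le|h|\le2r\}$ with $|\beta|\le C/r$. The function $\cV(b\beta g)=-b\beta(h)g(s)$ is $O(1/r)$ and vanishes outside
\[
Z_2=\{r\le|h|\le2r,\ s\in\supp g\}.
\]
In $Z_1\cup Z_2$, both $|y|$ and $|z|$ are comparable to $r$. Moreover, $yz>0$ in $Z_1$ and $yz<0$ in $Z_2$. By \eqref{Phi} and \eqref{G0},
\[
\Gamma_0\ge cr^{-2\gamma-2}h^2\quad\text{in }Z_1,\qquad\Gamma_0\ge cr^{-2\gamma}\quad\text{in }Z_2.
\]
Since $2\gamma<1$, for large $r$ the negative terms are at most $\Gamma_0/2$ in absolute value. We conclude that $\Gamma_*\ge\mu$ if $\min\{|y|,|z|\}\le1$, and $\Gamma_*\ge\Gamma_0/2$ otherwise. Finally, \eqref{Phi} and \eqref{G0} give $\Gamma_0\ge c(L)\mu$ when $1\le\min\{|y|,|z|\}\le L$.
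\end{proof}

\subsection{Proof of Theorem \ref{mono}}
Take $b$ and $G$ from Lemma \ref{wave}. Choose $L>1$ such that $\supp\Psi_1\subset(-L,L)$ and $\supp G\subset(-L,L)^2$.

For real $\phi,\chi\in C_0^\infty(-L,L)$ and large $\omega$, consider the rotating pair
\[
\Psi=\omega^{-1/2}(\phi,\chi),\qquad J=2\omega\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
For this pair, $U=\omega^{-1/2}(\phi'',\chi'')$ and $S=\omega^{1/2}(-\chi,\phi)+O(\omega^{-1/2})$. Hence, in $C^2(\bR^2)$,
\[
H_\Psi=k_{zz}-k_{yy}+O(1/\omega),\qquad k(y,z)=\phi(y)\chi(z)-\chi(y)\phi(z).
\]
The function $G$ can be approximated in $C^4$ by finite sums of such kernels $k$. To see this, truncate its Fourier series on $(-L,L)^2$, multiply by the same cutoff function in each variable, and antisymmetrize.

Let $(\Psi,J)$ now be the direct sum of $(\Psi_0,0)$, $(\sqrt b\,\Psi_1,0)$, and the finitely many rotating pairs obtained in this way. Then $\cV H_\Psi=\Gamma_*+\cV H'$, where $\|H'\|_{C^2}$ is as small as we wish. By \eqref{VC2} and Lemma \ref{wave}, we can ensure that
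\begin{equation}\label{two}
(S(y)-S(z))\cdot(U(y)-U(z))\ge\tfrac12c_L\mu\quad\text{if }\min\{|y|,|z|\}\le L.
\end{equation}
For $|y|\ge L$, only the first two components of $U$ and $S$ are nonzero, and they are given by \eqref{U0}.

It follows that the left-hand side of \eqref{two} is positive for all $y\ne z$. Letting $z\to y$ and $z\to\infty$ in \eqref{two}, and using \eqref{U0} for $|y|>L$, we also get $S'\cdot U'>0$ and $S\cdot U>0$ on $\bR$. Thus $U$ is an injective immersion which omits $0$ and tends to $0$ at $\pm\infty$. Lemma \ref{ext} applies to $\cC=U(\bR)\cup\{0\}$ with $F(U(y))=S(y)$ and $F(0)=0$. We obtain a smooth strongly monotone map $A_0$ with $S=A_0(U)$.

Define
\[
A(t,p)=R(t)A_0\big(R(t)^{-1}p\big),\qquad u=D\psi=\sqrt{-t}\,R(t)\Psi'(y).
\]
The matrix $D_pA$ is an orthogonal conjugate of a value of $DA_0$, and $|D_p^kA|\le C_k(-t)^{(k-1)\gamma/2}$ for $k\geq1$. So $A$ satisfies the conditions of the theorem. By \eqref{psi}, $\psi_t=A(t,D^2\psi)$, and hence $u_t=D(A(t,Du))$ for $t<0$.

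Where $|y|>L$, the only nonzero component of $Du$ is
\[
\int_0^\infty e^{r^2t-r|x|}r^{\gamma-1}\,dr,
\]
and $u_t=D^2u$. Therefore $u$ is smooth up to $t=0$ away from the origin, and $|Du(0,x)|=c|x|^{-\gamma}$ with $c>0$. By homogeneity, $|u|\le C\rho^{1-\gamma}$ and $|Du|\le C\rho^{-\gamma}$. Thus $u$ is continuous in $\overline Q$ and is a weak solution. \qed

\end{document}
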